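\documentclass[11pt,reqno,letterpaper]{amsart}

\usepackage{amssymb,amsmath,amsthm,amsfonts,enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Leb}{\mathrm{L}}

\begin{document}

\title[Minimal growth of unimodular multipliers]{Minimal growth of $\Leb^p$ norms of unimodular multipliers and Kahane's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how slowly the $\Leb^p(\R^n)$ norms of the Fourier multipliers with symbols $\exp(\ii\lambda\phi)$ can grow when the real phase $\phi$ is continuous and not affine. For all $|\lambda|\leq\Lambda$ outside a set of measure $O(\Lambda^\delta)$, these norms are at least $c_\delta\min\{\log\Lambda,p^\ast\}$, where $p^\ast=\max\{p,p/(p-1)\}$ and $c_\delta$ depends only on $\delta>0$. A piecewise linear phase shows that the order is sharp simultaneously in $\Lambda$ and $p$. The case $p=1$ proves Kahane's 1962 conjecture on the Beurling--Helson theorem: a continuous map $\varphi\colon\T\to\T$ with $\|e^{\ii k\varphi}\|_{A(\T)}=o(\log|k|)$ is affine. The same method shows that every nontrivial translation-invariant projection on $\Leb^p(\R^n)$ has norm at least a constant multiple of $p^\ast$.
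\end{abstract}

\maketitle

\section{Introduction}

For a bounded measurable function $m$ on $\R^n$ let $T_m$ be the operator defined by $\widehat{T_mf}=m\widehat{f}$, and let $\|T_m\|_{p\to p}\in[0,\infty]$ be its norm on $\Leb^p(\R^n)$. A real-valued \emph{phase} $\phi$ generates the operators
\[ T_\phi^\lambda := T_{\exp(\ii\lambda\phi)};\quad \lambda\in\R. \]
They form a unitary group on $\Leb^2(\R^n)$. If $\phi$ is affine, they are translations up to unimodular constants, and so they are isometries of every $\Leb^p(\R^n)$. For other phases one would like to know how their norms depend on $\lambda$ and on
\[ p^\ast:=\max\{p,p/(p-1)\}\in[2,\infty]. \]

Motivated by a question of Maz'ya \cite{Maz18}, Bulj and Kova\v{c} \cite{BK22} studied the \emph{fastest} possible growth for smooth phases homogeneous of degree zero. They bounded the norms by a multiple of $(p^\ast-1)|\lambda|^{n|1/p-1/2|}$ for $|\lambda|\geq1$, and they attained this order in even dimensions. Stolyarov \cite{Sto22} obtained the sharp power of $|\lambda|$ in all dimensions, and Bulj \cite{Bul23} showed that it is generic. This paper deals with the \emph{slowest} possible growth, with neither smoothness nor homogeneity assumed.

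That question goes back to the case $p=1$ and periodic symbols. Put $\T:=\R/2\pi\Z$ and let $\|f\|_{A(\T^n)}$ be the sum of the moduli of the Fourier coefficients of $f$. Beurling and Helson \cite{BH53} proved that a continuous map $\varphi\colon\T\to\T$ with $\sup_{k\in\Z}\|e^{\ii k\varphi}\|_{A(\T)}<\infty$ is affine, i.e., $\varphi(t)=\nu t+b$ with $\nu\in\Z$. Kahane \cite{Kah56} found that these norms are comparable to $\log|k|$ for piecewise linear maps that are not affine. In his 1962 ICM address he conjectured that nothing slower can occur; see also \cite[Chapter~VI]{Kah70}.

\begin{problem}[from \cite{Kah62}]\label{prob:Kahane}
Let $\varphi\colon\T\to\T$ be continuous and suppose that
\begin{equation}\label{eq:Kahane}
\|e^{\ii k\varphi}\|_{A(\T)}=o(\log|k|)\quad\text{as }|k|\to\infty.
\end{equation}
Must $\varphi$ be affine?
\end{problem}

The first affirmative result with an unbounded function in place of $\log|k|$ is due to Lebedev \cite{Leb12}, who could take $(\log\log|k|/\log\log\log|k|)^{1/12}$. Konyagin and Shkredov \cite{KS15} improved this to $(\log|k|)^{1/22}(\log\log|k|)^{-3/11}$, which is the best published result known to us. In the other direction, Lebedev \cite{Leb10} constructed nowhere linear $\mathrm{C}^1$ phases whose growth is arbitrarily close to logarithmic.

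For $1<p<\infty$, $p\neq2$, piecewise linear phases can give bounded groups. H\"{o}rmander \cite{Hor60} showed that non-affine $\mathrm{C}^2$ phases cannot. Lebedev and Olevski\u{\i} extended this to $\mathrm{C}^1$ phases \cite{LO94a}, and they proved that boundedness forces a phase to be locally affine off a closed null set \cite{LO06}. What remains to be asked for such $p$ is how small the norms can be in terms of $p^\ast$.

\smallskip
Our main result answers both questions at once.

\begin{theorem}\label{thm:main}
\begin{enumerate}[(a)]
\item\label{part:a}
For every $\delta\in(0,1)$ there is $c_\delta>0$ with the following property. Let $\phi$ be a continuous, non-affine, real-valued function on $\R^n$, $n\geq1$, or on $\R^n\setminus\{\mathbf{0}\}$, $n\geq2$. Then there is a finite constant $C_\phi$ such that, for every $p\in[1,\infty]$ and every interval of length $\Lambda\geq2$, the inequality
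\begin{equation}\label{eq:mainlower}
\|T_\phi^\lambda\|_{p\to p}\geq c_\delta\min\{\log\Lambda,\,p^\ast\}
\end{equation}
holds for all $\lambda$ in that interval outside a union of at most $C_\phi\Lambda^\delta$ intervals of length $1$.
\item\label{part:b}
For $\phi(\xi)=\max\{1-|\xi_1|,0\}$, all $p\in[1,\infty]$, and all $\lambda\in\R$ we have
\begin{equation}\label{eq:mainupper}
\|T_\phi^\lambda\|_{p\to p}\leq C\min\{\log(2+|\lambda|),\,p^\ast\}
\end{equation}
with an absolute constant $C$.
\end{enumerate}
\end{theorem}

Taking $\delta=1/2$ in part \eqref{part:a} we obtain an absolute constant $c>0$ such that
\[ \frac1N\sum_{k=1}^{N}\|T_\phi^k\|_{p\to p}\geq c\min\{\log N,\,p^\ast\} \]
for all $p$, as soon as $N$ exceeds a threshold depending only on $\phi$. Thus the factor $p^\ast-1$, which \cite{BK22} exhibits for particular smooth phases, is unavoidable for every continuous non-affine phase.

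A continuous map $\varphi\colon\T^n\to\T$ lifts to a continuous function $\phi\colon\R^n\to\R$, which is affine only when $\varphi$ is. For $k\in\Z$ the operator $T_\phi^k$ is convolution with a discrete measure of total variation $\|e^{\ii k\varphi}\|_{A(\T^n)}$, provided that this number is finite. The case $p=1$ of \eqref{eq:mainlower} therefore gives the following.

\begin{corollary}\label{cor:Kahane}
Let $\varphi\colon\T^n\to\T$ be continuous and not affine. For every $\delta\in(0,1)$ and $N\geq2$, all but $O_\varphi(N^\delta)$ integers $k\in[-N,N]$ satisfy
\[ \|e^{\ii k\varphi}\|_{A(\T^n)}\geq c_\delta\log N. \]
In particular, the answer to Problem~\ref{prob:Kahane} is affirmative.
\end{corollary}

The method also applies to discontinuous symbols. Lebedev and Olevski\u{\i} \cite{LO94b} described the topological structure of sets whose indicator functions are $\Leb^p$ multipliers. The next theorem says that, up to an absolute constant, no such set has a smaller multiplier norm than a half-space.

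\begin{theorem}\label{thm:proj}
There is an absolute constant $c>0$ such that $\|T_{\one_G}\|_{p\to p}\geq c\,p^\ast$ whenever $1<p<\infty$ and both $G\subset\R^n$ and its complement have positive measure.
\end{theorem}

Both theorems follow from a general lower bound for one-dimensional multipliers. Write
\[ e_\xi(x):=e^{2\pi\ii x\xi},\qquad w_L(x):=\max\{0,\,1-|2x/L-1|\}, \]
so that $w_L$ is the tent function over $[0,L]$. For a symbol $m$ on $\R$ and numbers $\xi\in\R$ and $h,L>0$ define the \emph{defect}
\begin{equation}\label{eq:defect}
D(m;\xi,h,L):=\frac3L\int_\R\big|u_1u_{-1}-u_0^2\big|\dd x,\qquad u_l:=T_m(w_Le_{\xi+lh}).
\end{equation}
It vanishes if $T_m$ is a multiple of a translation. It is also small if the kernel of $T_m$ consists of clusters that are much narrower than $1/h$ and much more than $L$ apart. So it detects structure of the kernel between the scales $1/h$ and $L$.

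\begin{theorem}\label{thm:general}
For every $\delta\in(0,1]$ there is $c'_\delta>0$ with the following property. Let $m$ be a measurable function on $\R$ with $|m|\leq1$. Let $\xi_1,\dots,\xi_k\in\R$, let $h_1,\dots,h_k>0$, and let $L_1\leq\dots\leq L_k$ be integer powers of $2$. Suppose that
\begin{equation}\label{eq:hyp}
D(m;\xi_j,h_j,L_j)\geq\delta\quad(1\leq j\leq k),\qquad L_jh_{j+1}\leq\frac{\delta}{100}\quad(1\leq j<k).
\end{equation}
Then $\|T_m\|_{p\to p}\geq c'_\delta\min\{k,p^\ast\}$ for every $p\in[1,\infty]$.
\end{theorem}

The frequencies $\xi_j$ are unrelated to one another, and the gaps between the scales may be arbitrarily large. Theorem~\ref{thm:general} is proved in Section~\ref{sec:general} by following a convex functional along a chain of partitions. Exploiting a range of scales on which a monotone quantity hardly changes is a familiar idea; for Wiener norms see Green and Konyagin \cite{GK09} and Sanders \cite{San07}. Our functional is quadratic near zero, which lets it interact with Plancherel's theorem, and linear at infinity, which keeps the final bound linear in $k$. Test functions with a bounded amount of information per scale are reminiscent of the martingale lower bounds of Geiss, Montgomery-Smith, and Saksman \cite{GMS10}.

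In Section~\ref{sec:lower} we attach a range of scales to each size of the difference $|\lambda-\lambda'|$, and we show that at least one of $e^{\ii\lambda\phi}$ and $e^{\ii\lambda'\phi}$ has a large defect in that range. An interval of length $\Lambda$ produces about $\log\Lambda$ such ranges, and a counting argument shows that most $\lambda$ collect a positive proportion of them. In contrast with \cite{KS15}, no additive combinatorics is needed.

\section{Preliminaries}

\subsection{Notation and terminology}

We write $A\lesssim B$ if $A\leq CB$ for an absolute constant $C$. The Fourier transform is $\widehat{f}(\xi)=\int f(x)e^{-2\pi\ii x\cdot\xi}\dd x$, and $\|\cdot\|_p$ is the $\Leb^p$ norm with respect to Lebesgue measure. The measure of a set $F$ is $|F|$, and the number of its elements is $\#F$. If $L$ is an integer power of $2$, then the \emph{dyadic intervals} of length $L$ are $[aL,(a+1)L)$, $a\in\Z$.

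We use the following standard facts; see \cite[Section~2.5]{Gra14}. The norm $\|T_m\|_{p\to p}$ is unchanged when $p$ is replaced by its conjugate exponent, and
\[ \|m\|_\infty\leq\|T_m\|_{p\to p}\leq\|T_m\|_{1\to1}. \]
If $m$ is continuous, then its restriction to any line has one-dimensional multiplier norm at most $\|T_m\|_{p\to p}$; this is de Leeuw's theorem \cite{dL65}. By mollifying $m$ and passing to the limit, the same holds when $m$ is only continuous at each point of the line. For measurable $m$ and $1<p<\infty$ it holds for almost every line parallel to a given coordinate axis \cite[Theorem~2.5.16]{Gra14}.

Finally, we need Khintchine's inequality for complex numbers $b_J$ and independent random signs $\epsilon_J$:
\begin{equation}\label{eq:Khintchine}
\Big(\sum_J|b_J|^2\Big)^{1/2}\leq2\,\E\Big|\sum_J\epsilon_Jb_J\Big|.
\end{equation}

\subsection{Properties of wave packets}

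Direct computation gives
\begin{equation}\label{eq:window}
\|w_L\|_2^2=\frac L3,\qquad\|w_L'\|_2^2=\frac4L,\qquad|\widehat{w_L}(\eta)|=\frac L2\Big(\frac{\sin(\pi L\eta/2)}{\pi L\eta/2}\Big)^2.
\end{equation}
If $\ell$ is a real affine function, then replacing $m$ by $me^{\ii\ell}$ translates the three functions $u_l$ in \eqref{eq:defect} by the same amount and multiplies them by the same unimodular constant. Hence
\begin{equation}\label{eq:invariance}
D(me^{\ii\ell};\xi,h,L)=D(m;\xi,h,L).
\end{equation}

\begin{lemma}\label{lm:packet}
If $|m|\leq1$ and $u=T_m(w_Le_\xi)$, then $\sum_{a\in\Z}|u(x+aL)|^2\leq1$ for every $x\in\R$.
\end{lemma}

\begin{proof}
The function $|\widehat{w_L}|$ is the Fourier transform of $w_L(\cdot+L/2)$, so Poisson summation gives $\sum_{j\in\Z}|\widehat{w_L}(\eta+j/L)|=L$. The numbers $u(x+aL)$ are the Fourier coefficients of the $1/L$-periodic function
\[ \eta\mapsto\frac1L\sum_{j\in\Z}m(\eta+j/L)\,\widehat{w_L}(\eta+j/L-\xi)\,e^{2\pi\ii x(\eta+j/L)}, \]
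with respect to normalized measure on a period. This function has modulus at most $1$, and Bessel's inequality completes the proof.
\end{proof}

\subsection{A convex function}

For $t\geq0$ put $\Phi(t):=t-1+e^{-t}$. Then
\begin{equation}\label{eq:Phisize}
0\leq\Phi(t)\leq\min\{t,t^2\}\leq t^p;\quad 1\leq p\leq2.
\end{equation}

\begin{lemma}\label{lm:Phi}
Let $t_1\geq t_2\geq\dots\geq t_r\geq0$ and $\rho:=t_2+\dots+t_r$. Then
\[ \Phi(t_1+\dots+t_r)-\Phi(t_1)-\dots-\Phi(t_r)\geq\tfrac19\min\{1,\rho\}^2. \]
\end{lemma}

\begin{proof}
The identity
\[ \Phi(s+t)-\Phi(s)-\Phi(t)=(1-e^{-s})(1-e^{-t}) \]
shows that $\Phi$ is superadditive. Let $s$ be the sum of the terms with odd indices and $t$ the sum of those with even indices. Then $s\geq t\geq\rho/2$, so the quantity in the lemma is at least $(1-e^{-\rho/2})^2$. By concavity, $1-e^{-\rho/2}\geq(1-e^{-1/2})\min\{1,\rho\}\geq\frac13\min\{1,\rho\}$.
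\end{proof}

\section{Proof of the upper bound in Theorem~\ref{thm:main}}

This is a classical computation, included for completeness. The symbol depends only on $\xi_1$, so we may take $n=1$. We have
\[ e^{\ii\lambda\phi(\xi)}=1-\one_{[-1,1]}(\xi)+e^{\ii\lambda(1+\xi)}\one_{[-1,0)}(\xi)+e^{\ii\lambda(1-\xi)}\one_{[0,1]}(\xi). \]
By M.~Riesz's theorem the indicator function of an interval has multiplier norm $\lesssim p^\ast$. Therefore $\|T_\phi^\lambda\|_{p\to p}\lesssim p^\ast$.

The same formula shows that the inverse Fourier transform $K$ of $e^{\ii\lambda\phi}-1$ satisfies
\[ |K(x)|\lesssim\sum_{a\in\{0,\pm\lambda/2\pi\}}(1+|x-a|)^{-1}. \]
Since $e^{\ii\lambda\phi}-1$ is Lipschitz and compactly supported, we may integrate by parts once and then evaluate the integrals over $[-1,0]$ and $[0,1]$. This gives $|K(x)|\lesssim|\lambda|x^{-2}$ for $|x|\geq|\lambda|+1$. Consequently $\|T_\phi^\lambda\|_{p\to p}\leq1+\|K\|_1\lesssim\log(2+|\lambda|)$, and \eqref{eq:mainupper} follows.

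\section{Proof of Theorem~\ref{thm:general}}\label{sec:general}

Write $T:=T_m$. By duality we may assume $1\leq p\leq2$, and we may assume $\|T\|_{p\to p}<\infty$. If $k>p^\ast$, we keep only the first $\lfloor p^\ast\rfloor\geq p^\ast/2$ indices. Thus it suffices to prove $\|T\|_{p\to p}\geq c'_\delta k$ under the assumption
\begin{equation}\label{eq:ksmall}
k\leq p^\ast.
\end{equation}

\subsection{Test functions}

Put $B:=[0,L_k)$ and $\varepsilon:=\delta/50$. Choose a finite $\varepsilon$-dense subset $Z=-Z$ of the closed unit disk and a finite $\varepsilon$-dense subset $Z'$ of the unit circle. Let $A$ be the larger of their cardinalities; it depends only on $\delta$.

Let $\mathcal{J}_j$ be the set of dyadic intervals of length $L_j$ contained in $B$. For $J\in\mathcal{J}_j$ let $w_J$ be the translate of $w_{L_j}$ supported in the closure of $J$. By rounding we obtain measurable functions $a_j\colon B\to Z$ and $s_j\colon B\to Z'$ such that
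\begin{equation}\label{eq:rounding}
|a_j-w_Je_{\xi_j}|\leq\varepsilon\ \text{ on each }J\in\mathcal{J}_j,\qquad|s_j-e_{h_j}|\leq\varepsilon+\frac{2\pi\delta}{100}\ \text{ on }B.
\end{equation}
For $j\geq2$ we also require that $s_j$ be constant on each interval from $\mathcal{J}_{j-1}$. This is possible because $e_{h_j}$ varies by at most $2\pi h_jL_{j-1}\leq2\pi\delta/100$ on such an interval. Take independent random signs $\epsilon_{j,J}$ and put
\[ g_j:=\sum_{J\in\mathcal{J}_j}\epsilon_{j,J}\,a_j\one_J. \]

We consider two kinds of partitions of $B$.
\begin{itemize}
\item For $1\leq j\leq k$ let $\mathcal{P}_j$ consist of the level sets of $(s_j,\dots,s_k)$, and let $\mathcal{P}_{k+1}:=\{B\}$. These partitions are not random. The partition $\mathcal{P}_j$ refines $\mathcal{P}_{j+1}$, and every member of $\mathcal{P}_{j+1}$ is a union of intervals from $\mathcal{J}_j$.
\item Let $\mathcal{F}$ consist of the level sets of $(g_1,\dots,g_k,s_1,\dots,s_k)$. This partition is random, it refines $\mathcal{P}_1$, and $\#\mathcal{F}\leq A^{2k}$.
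\end{itemize}

For $x\in\R$ and a union $E$ of members of $\mathcal{P}_1$ define
\[ \nu_x(E):=\E\sum_{F\in\mathcal{F},\,F\subseteq E}|T\one_F(x)|. \]
This is an additive function of $E$. The expectation is a finite average and only finitely many functions will be involved, so we disregard null sets of $x$.

Suppose that a random function $f$ is constant on each member of $\mathcal{F}$ and that $|f|\leq2\cdot\one_E$. Then
\begin{equation}\label{eq:dominate}
\E|Tf(x)|\leq2\nu_x(E).
\end{equation}
Moreover, Minkowski's and H\"{o}lder's inequalities give
\begin{equation}\label{eq:totalmass}
\Big(\int_\R\nu_x(B)^p\dd x\Big)^{1/p}\leq\|T\|_{p\to p}\,\E\sum_{F\in\mathcal{F}}|F|^{1/p}\leq\|T\|_{p\to p}\,A^{2k(1-1/p)}|B|^{1/p}.
\end{equation}

\subsection{Summing over the scales}

For $1\leq j\leq k$, $E\in\mathcal{P}_{j+1}$, and $x\in\R$, let $z_j(x,E)$ be a point $z\in Z'$ that maximizes $\nu_x(E\cap\{s_j=z\})$. Ties are broken by a fixed ordering of $Z'$. Put
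\[ \rho_j(x,E):=\nu_x\big(E\cap\{s_j\neq z_j(x,E)\}\big),\qquad X_j:=\int_\R\sum_{E\in\mathcal{P}_{j+1}}\min\{1,\rho_j(x,E)\}^2\dd x. \]
Applying Lemma~\ref{lm:Phi} to the members of $\mathcal{P}_j$ inside each $E\in\mathcal{P}_{j+1}$, we get
\[ \frac19\sum_{E\in\mathcal{P}_{j+1}}\min\{1,\rho_j(x,E)\}^2\leq\sum_{E\in\mathcal{P}_{j+1}}\Phi(\nu_x(E))-\sum_{E\in\mathcal{P}_j}\Phi(\nu_x(E)). \]
When we sum over $j$, the right-hand side telescopes to at most $\Phi(\nu_x(B))$. Now integrate in $x$ and use \eqref{eq:Phisize} and \eqref{eq:totalmass}. Since $2k(p-1)\leq4$ by \eqref{eq:ksmall}, the result is
\begin{equation}\label{eq:sumX}
\sum_{j=1}^kX_j\leq9A^4\,\|T\|_{p\to p}^p\,|B|.
\end{equation}

\subsection{A single scale}

We claim that
\begin{equation}\label{eq:singleX}
X_j\geq2^{-10}\delta^2|B|;\quad 1\leq j\leq k.
\end{equation}
Fix $j$, and abbreviate $z:=z_j(x,E)$ and $\rho:=\rho_j(x,E)$. For $J\in\mathcal{J}_j$ and $l\in\{-1,0,1\}$ put
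\[ U_{J,l}:=T(w_Je_{\xi_j+lh_j}),\qquad V_{J,l}:=T(\one_Ja_js_j^l). \]
Sums over $J$ below run over $\mathcal{J}_j$, and sums over $E$ run over $\mathcal{P}_{j+1}$. For $l=\pm1$ define
\[ R_l(x,E):=\Big(\sum_{J\subseteq E}\big|U_{J,l}(x)-z^lU_{J,0}(x)\big|^2\Big)^{1/2},\qquad M_l:=\Big(\int_\R\sum_ER_l(x,E)^2\dd x\Big)^{1/2}. \]
We estimate $M_l$ from both sides.

\smallskip
\emph{Lower estimate.}
Let $u_l$ be the functions from the definition of $D(m;\xi_j,h_j,L_j)$, and let $b$ be the left endpoint of $J$. Translation invariance of $T$ gives
\begin{equation}\label{eq:translate}
U_{J,l}(x)=e_{\xi_j+lh_j}(b)\,u_l(x-b).
\end{equation}
Hence, by \eqref{eq:hyp},
\[ \sum_J\big\|U_{J,1}U_{J,-1}-U_{J,0}^2\big\|_1=\frac{|B|}3D(m;\xi_j,h_j,L_j)\geq\frac{\delta|B|}3. \]
Since $|z|=1$, we can write
\[ U_{J,1}U_{J,-1}-U_{J,0}^2=(U_{J,1}-zU_{J,0})U_{J,-1}+zU_{J,0}(U_{J,-1}-z^{-1}U_{J,0}). \]
Also, $\sum_J\|U_{J,l}\|_2^2\leq|B|/3$ by Plancherel's theorem and \eqref{eq:window}. The Cauchy--Schwarz inequality now yields $\delta|B|/3\leq(M_1+M_{-1})(|B|/3)^{1/2}$, so that
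\begin{equation}\label{eq:Mlower}
\max\{M_1,M_{-1}\}\geq\frac\delta4|B|^{1/2}.
\end{equation}

\smallskip
\emph{Upper estimate.}
For each fixed $\zeta\in Z'$, the function $\one_Eg_j(s_j^l-\zeta^l)$ is constant on the members of $\mathcal{F}$, has modulus at most $2$, and vanishes outside $E\cap\{s_j\neq\zeta\}$. As $E$ is a union of intervals from $\mathcal{J}_j$, its image under $T$ is
\[ \sum_{J\subseteq E}\epsilon_{j,J}(V_{J,l}-\zeta^lV_{J,0}). \]
Apply \eqref{eq:Khintchine} and \eqref{eq:dominate} at the point $x$, and choose $\zeta=z$; note that $z$ does not depend on the signs. We obtain
\[ \Big(\sum_{J\subseteq E}\big|V_{J,l}(x)-z^lV_{J,0}(x)\big|^2\Big)^{1/2}\leq4\rho. \]
Thus $R_l\leq4\rho+Y_l+Y_0$, where
\[ Y_l(x,E):=\Big(\sum_{J\subseteq E}|U_{J,l}(x)-V_{J,l}(x)|^2\Big)^{1/2}. \]
On the other hand, Lemma~\ref{lm:packet} and \eqref{eq:translate} show that $R_l\leq2$. Together these bounds give
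\begin{equation}\label{eq:Rbound}
R_l(x,E)\leq4\min\{1,\rho\}+Y_l(x,E)+Y_0(x,E).
\end{equation}
By \eqref{eq:rounding} and $|m|\leq1$,
\[ \int_\R\sum_EY_0^2\dd x\leq\varepsilon^2|B|,\qquad\int_\R\sum_EY_{\pm1}^2\dd x\leq\Big(2\varepsilon+\frac{2\pi\delta}{100}\Big)^2|B|. \]
Since $3\varepsilon+2\pi\delta/100=(3+\pi)\delta/50<\delta/8$, Minkowski's inequality applied to \eqref{eq:Rbound} yields
\[ M_l\leq4X_j^{1/2}+\frac\delta8|B|^{1/2};\quad l=\pm1. \]
Comparing this with \eqref{eq:Mlower} proves \eqref{eq:singleX}.

\smallskip
Finally, \eqref{eq:sumX} and \eqref{eq:singleX} give $\|T\|_{p\to p}^p\geq\gamma k$, where $\gamma:=2^{-10}\delta^2/(9A^4)<1$. By \eqref{eq:ksmall},
\[ \|T\|_{p\to p}\geq\gamma k^{1/p}=\gamma k\cdot k^{-1/p^\ast}\geq\gamma k\cdot k^{-1/k}\geq\gamma k/2. \]
This completes the proof of Theorem~\ref{thm:general}.

\section{Proof of the lower bound in Theorem~\ref{thm:main}}\label{sec:lower}

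Under the hypotheses of part \eqref{part:a} there is a line, contained in the domain of $\phi$, on which $\phi$ is not affine. Indeed,if $\phi$ is affine on all lines that miss the origin, then it is locally affine by continuity, and $\R^n\setminus\{\mathbf{0}\}$ is connected for $n\geq2$. By de Leeuw's theorem we may therefore assume that $\phi\colon\R\to\R$ is continuous and that it is not affine on a compact interval $I$.

\subsection{Pairs of symbols}

The following lemma is where unimodularity is used. No regularity of $m$ is required.

\begin{lemma}\label{lm:pair}
Let $m$ and $v$ be unimodular measurable functions on $\R$. Let $v_{-1},v_0,v_1$ be unimodular numbers with $v_1v_{-1}=-v_0^2$, and suppose that
\begin{equation}\label{eq:pairhyp}
\frac3L\int_\R|v(\eta)-v_l|^2\,|\widehat{w_L}(\eta-\xi-lh)|^2\dd\eta\leq\frac1{16};\quad l=-1,0,1.
\end{equation}
Then $D(m;\xi,h,L)+D(mv;\xi,h,L)\geq1$.
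\end{lemma}

\begin{proof}
Let $u_l$ and $\widetilde{u}_l$ be the functions in \eqref{eq:defect} for $m$ and for $mv$, respectively. All six have $\Leb^2$ norm $\sqrt{L/3}$, and \eqref{eq:pairhyp} says that $\|\widetilde{u}_l-v_lu_l\|_2\leq\frac14\sqrt{L/3}$. By the Cauchy--Schwarz inequality, $\widetilde{u}_1\widetilde{u}_{-1}-\widetilde{u}_0^2$ is within $\Leb^1$ distance $L/3$ of
\[ v_1v_{-1}u_1u_{-1}-v_0^2u_0^2=-v_0^2\big(u_1u_{-1}-u_0^2\big)-2v_0^2u_0^2. \]
The last term has $\Leb^1$ norm $2L/3$, and the triangle inequality finishes the proof.
\end{proof}

\subsection{Choice of scales}

For $t\geq0$ and $[\xi-t,\xi+t]\subseteq I$ denote
\[ \Delta_t\phi(\xi):=\phi(\xi+t)-2\phi(\xi)+\phi(\xi-t). \]
Only such pairs $(\xi,t)$ are considered below. The maximum of $|\Delta_t\phi(\xi)|$ over all of them is positive, and we write it as $\pi/\kappa_0$. For $\kappa\geq\kappa_0$ let $H(\kappa)$ be the least $t$ such that $\kappa|\Delta_t\phi(\xi)|\geq\pi$ for some $\xi$. By compactness and continuity, $H(\kappa)$ exists and is positive, $H$ is nonincreasing, and
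\begin{equation}\label{eq:H}
\kappa|\Delta_t\phi(\xi)|\leq\pi\quad\text{whenever }t\leq H(\kappa),
\end{equation}
with equality for $t=H(\kappa)$ and some $\xi$. The identity
\[ \Delta_{2t}\phi(\xi)=\Delta_t\phi(\xi-t)+2\Delta_t\phi(\xi)+\Delta_t\phi(\xi+t) \]
shows that
\begin{equation}\label{eq:halving}
H(4\kappa)\leq H(\kappa)/2.
\end{equation}

\begin{lemma}\label{lm:phase}
Let $\kappa:=\lambda'-\lambda\geq\kappa_0$. There are $\xi\in\R$ and $0<h\leq H(\kappa)$ such that
\[ D(e^{\ii\lambda\phi};\xi,h,L)+D(e^{\ii\lambda'\phi};\xi,h,L)\geq1\quad\text{for all }L\geq800/H(64\kappa). \]
\end{lemma}

\begin{proof}
We use an elementary fact twice. If a continuous real function vanishes at the endpoints of a compact interval and all of its second differences within that interval have modulus at most $\beta$, then its modulus is at most $\beta$. To see this, take a point where the modulus attains its maximum $\mu$, and consider the second difference centered there that reaches the nearer endpoint. It gives $2\mu\leq\beta+\mu$.

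Put $t:=H(\kappa)$ and $t':=H(64\kappa)\leq t$. Choose $\xi$ with $\kappa|\Delta_t\phi(\xi)|=\pi$, and let $K:=[\xi-t,\xi+t]$. Let $\ell$ be the affine function for which $\psi:=\kappa\phi-\ell$ vanishes at the endpoints of $K$. Then $\psi(\xi)=\pm\pi/2$. Hence the numbers $v_l:=e^{\ii\psi(\xi+lt)}$ satisfy
\[ v_1v_{-1}=1=-v_0^2. \]

By \eqref{eq:H} and the fact above, $|\psi|\leq\pi$ on $K$. Likewise, on every subinterval of $K$ of length $2t'$, the function $\psi$ is within $\pi/64$ of its chord, and this chord has slope at most $\pi/t'$ in modulus. With $\tau:=t'/100$ we conclude that
\begin{equation}\label{eq:osc}
|\psi(\eta)-\psi(\eta')|\leq\frac\pi{32}+\frac{2\pi}{100}<\frac16\quad\text{if }\eta,\eta'\in K\text{ and }|\eta-\eta'|\leq2\tau.
\end{equation}

Put $h:=t-\tau$ and $v:=e^{\ii\psi}$. If $|\eta-\xi-lh|\leq\tau$, then $\eta\in K$ and $|\eta-\xi-lt|\leq2\tau$, so $|v(\eta)-v_l|\leq1/6$ by \eqref{eq:osc}. For the remaining $\eta$ we use $|v-v_l|\leq2$ together with
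\[ \frac3L\int_{|\eta|>\tau}|\widehat{w_L}(\eta)|^2\dd\eta\leq\frac3L\cdot\frac{\|w_L'\|_2^2}{4\pi^2\tau^2}=\frac3{\pi^2L^2\tau^2}. \]
Since $L\tau\geq8$, the left-hand side of \eqref{eq:pairhyp} is at most $1/36+12/(64\pi^2)<1/16$. It remains to apply Lemma~\ref{lm:pair} with $m=e^{\ii\lambda\phi}$, noting that $mv=e^{\ii\lambda'\phi}e^{-\ii\ell}$, and to use \eqref{eq:invariance}.
\end{proof}

For each integer $j\geq0$ put $H_j:=H(4^j\kappa_0)$, and let $L_j$ be the power of $2$ in the interval $[800/H_{j+4},\,1600/H_{j+4})$. The numbers $L_j$ are increasing. For $\lambda\in\R$ define
\[ S(\lambda):=\big\{j\geq0:\ D(e^{\ii\lambda\phi};\xi,h,L_j)\geq\tfrac12\text{ for some }\xi\in\R\text{ and }0<h\leq H_j\big\}. \]
These sets have two properties.

First, if $4^j\kappa_0\leq\kappa<4^{j+1}\kappa_0$, then $H(\kappa)\leq H_j$ and $H(64\kappa)\geq H_{j+4}$. Thus Lemma~\ref{lm:phase} gives, for every $j\geq0$,
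\begin{equation}\label{eq:cover}
4^j\kappa_0\leq|\lambda-\lambda'|<4^{j+1}\kappa_0\quad\Longrightarrow\quad j\in S(\lambda)\cup S(\lambda').
\end{equation}

Second, if $j'\geq j+23$, then \eqref{eq:halving} gives $L_jH_{j'}\leq1600\cdot2^{-19}<1/200$. So any finitely many elements of $S(\lambda)$ from one residue class modulo $23$ provide data satisfying \eqref{eq:hyp} with $\delta=1/2$. Theorem~\ref{thm:general} yields an absolute constant $C_0\geq1$ such that
\begin{equation}\label{eq:countS}
\min\{\#S(\lambda),\,p^\ast\}\leq C_0\|T_\phi^\lambda\|_{p\to p}
\end{equation}
for all $\lambda\in\R$ and $p\in[1,\infty]$.

\subsection{Counting the exceptional parameters}

The next lemma is a variant of Kraft's inequality. It uses only \eqref{eq:cover}.

\begin{lemma}\label{lm:count}
Let $M\geq0$ be an integer and let $0<a\leq1$. Let $W\subset\R$ be a finite set of diameter less than $4^M\kappa_0$ whose points are at least $\kappa_0$ apart. Then
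\[ \sum_{\lambda\in W}a^{\#(S(\lambda)\cap[0,M))}\leq(1+4a)^M. \]
\end{lemma}

\begin{proof}
We use induction on $M$. If $M=0$, then $W$ has at most one point. Let $M\geq1$. By \eqref{eq:cover}, the points $\lambda\in W$ with $M-1\notin S(\lambda)$ form a set of diameter less than $4^{M-1}\kappa_0$, so they contribute at most $(1+4a)^{M-1}$. The other points can be split into four sets of diameter less than $4^{M-1}\kappa_0$. Each of these points carries an extra factor $a$, so together they contribute at most $4a(1+4a)^{M-1}$.
\end{proof}

We can now prove part \eqref{part:a}. Given $\delta\in(0,1)$, put
\[ a:=\frac\delta8,\qquad c_\delta:=\frac{\delta}{2C_0\log(8/\delta)}, \]
and note that $C_0c_\delta<1$. Fix $p$ and an interval of length $\Lambda\geq2$. Among the points of this interval at which \eqref{eq:mainlower} fails, choose a maximal set $W$ of points that are at least $\kappa_0$ apart. For $\lambda\in W$, inequality \eqref{eq:countS} gives
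\[ \min\{\#S(\lambda),p^\ast\}<C_0c_\delta\min\{\log\Lambda,p^\ast\}, \]
which forces $\#S(\lambda)<C_0c_\delta\log\Lambda$. Hence $a^{\#S(\lambda)}\geq\Lambda^{-\delta/2}$.

Let $M\geq0$ be the least integer with $4^M\kappa_0>\Lambda$, so that $4^M\leq(1+4/\kappa_0)\Lambda$. By Lemma~\ref{lm:count},
\[ \#W\leq\Lambda^{\delta/2}(1+\delta/2)^M\leq\Lambda^{\delta/2}\,4^{\delta M/2}\leq(1+4/\kappa_0)\Lambda^\delta. \]
By maximality, each point of the interval at which \eqref{eq:mainlower} fails lies within distance $\kappa_0$ of $W$. All such points are therefore covered by $\lceil2\kappa_0\rceil\,\#W$ intervals of length $1$. Since $\kappa_0$ depends only on $\phi$, the proof of Theorem~\ref{thm:main} is complete.

\section{Proof of Theorem~\ref{thm:proj}}

The function $\one_G$ is not constant almost everywhere. By Fubini's theorem there is a coordinate direction such that $\one_G$ fails to be almost everywhere constant on a positive-measure family of lines in that direction. Restricting to almost any line from this family, we may assume $n=1$.

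Put $v:=2\cdot\one_G-1$. This function cannot be invariant under all small translations. So there are arbitrarily small $h>0$ for which $v(\xi+h)=-v(\xi-h)$ on a set of $\xi$ of positive measure. For such an $h$, choose $\xi$ in this set so that $\xi-h$, $\xi$, and $\xi+h$ are Lebesgue points of $v$. The numbers $v_l:=v(\xi+lh)$ satisfy $v_1v_{-1}=-1=-v_0^2$.

By \eqref{eq:window}, the functions $(3/L)|\widehat{w_L}|^2$ are $\Leb^1$-normalized dilates of a single function with an integrable, even, radially decreasing majorant. Hence \eqref{eq:pairhyp} holds for all sufficiently large $L$. The constant symbol $m=1$ has defect zero, so Lemma~\ref{lm:pair} gives $D(v;\xi,h,L)\geq1$ for all sufficiently large $L$.

Choosing $(\xi_1,h_1),L_1,(\xi_2,h_2),L_2,\dots$ in this order, we can satisfy \eqref{eq:hyp} for the symbol $v$, with $\delta=1$ and with any $k$. Theorem~\ref{thm:general} then gives
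\[ c'_1p^\ast\leq\|T_v\|_{p\to p}\leq2\|T_{\one_G}\|_{p\to p}+1\leq3\|T_{\one_G}\|_{p\to p}. \]

\section{Closing remarks}

\begin{remark}
Bounded norms are much rarer than Corollary~\ref{cor:Kahane} indicates. Take $a=1/(M+1)$ in Lemma~\ref{lm:count} and use \eqref{eq:countS} with $p=1$. It follows that, for a continuous non-affine map $\varphi\colon\T\to\T$ and $K\geq1$, any $N\geq2$ consecutive integers include only $O_{\varphi,K}((\log N)^{C_0K})$ values of $k$ with $\|e^{\ii k\varphi}\|_{A(\T)}\leq K$.
\end{remark}

\begin{remark}
The symbol $m$ in Lemma~\ref{lm:pair} is arbitrary, and the phase is only examined on the interval $I$. So in one dimension Theorem~\ref{thm:main}\eqref{part:a} remains true, with the same proof, for the symbols $m_0e^{\ii\lambda\phi}$. Here $m_0$ is any unimodular measurable function, and $\phi$ is any real measurable function that is continuous and not affine on some compact interval. The constants do not depend on $m_0$.
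\end{remark}

\begin{remark}
Our argument compares two values of the parameter, so it gives no information about a single prescribed $\lambda$. This is enough for Problem~\ref{prob:Kahane}, because \eqref{eq:Kahane} concerns all large $k$. We have not proved that $\|e^{\ii k\varphi}\|_{A(\T)}\geq c\log|k|$ for \emph{every} large $|k|$, and we have not tried to optimize the constants.
\end{remark}

\begin{thebibliography}{99}

\bibitem{BH53}
A. Beurling and H. Helson, \emph{Fourier--Stieltjes transforms with bounded powers}, Math. Scand. \textbf{1} (1953), 120--126.

\bibitem{Bul23}
A. Bulj, \emph{Generic norm growth of powers of homogeneous unimodular Fourier multipliers}, arXiv:2308.10582.

\bibitem{BK22}
A. Bulj and V. Kova\v{c}, \emph{Asymptotic behavior of $\Leb^p$ estimates for a class of multipliers with homogeneous unimodular symbols}, arXiv:2203.04035.

\bibitem{dL65}
K. de Leeuw, \emph{On $L_p$ multipliers}, Ann. of Math. (2) \textbf{81} (1965), 364--379.

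\bibitem{GMS10}
S. Geiss, S. Montgomery-Smith, and E. Saksman, \emph{On singular integral and martingale transforms}, Trans. Amer. Math. Soc. \textbf{362} (2010), 553--575.

\bibitem{Gra14}
L. Grafakos, \emph{Classical Fourier analysis}, 3rd ed., Springer, New York, 2014.

\bibitem{GK09}
B. Green and S. Konyagin, \emph{On the Littlewood problem modulo a prime}, Canad. J. Math. \textbf{61} (2009), 141--164.

\bibitem{Hor60}
L. H\"{o}rmander, \emph{Estimates for translation invariant operators in $L^p$ spaces}, Acta Math. \textbf{104} (1960), 93--140.

\bibitem{Kah56}
J.-P. Kahane, \emph{Sur certaines classes de s\'{e}ries de Fourier absolument convergentes}, J. Math. Pures Appl. (9) \textbf{35} (1956), 249--259.

\bibitem{Kah62}
J.-P. Kahane, \emph{Transform\'{e}es de Fourier des fonctions sommables}, Proc. Internat. Congr. Mathematicians (Stockholm, 1962), Inst. Mittag-Leffler, Djursholm, 1963, 114--131.

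\bibitem{Kah70}
J.-P. Kahane, \emph{S\'{e}ries de Fourier absolument convergentes}, Springer, Berlin, 1970.

\bibitem{KS15}
S. V. Konyagin and I. D. Shkredov, \emph{A quantitative version of the Beurling--Helson theorem}, Funct. Anal. Appl. \textbf{49} (2015), 110--121.

\bibitem{Leb10}
V. V. Lebedev, \emph{Quantitative estimates in Beurling--Helson type theorems}, Sb. Math. \textbf{201} (2010), 1811--1836.

\bibitem{Leb12}
V. V. Lebedev, \emph{Absolutely convergent Fourier series. An improvement of the Beurling--Helson theorem}, Funct. Anal. Appl. \textbf{46} (2012), 121--132.

\bibitem{LO94a}
V. Lebedev and A. Olevski\u{\i}, \emph{$C^1$ changes of variable: Beurling--Helson type theorem and H\"{o}rmander conjecture on Fourier multipliers}, Geom. Funct. Anal. \textbf{4} (1994), 213--235.

\bibitem{LO94b}
V. Lebedev and A. Olevski\u{\i}, \emph{Idempotents of Fourier multiplier algebra}, Geom. Funct. Anal. \textbf{4} (1994), 539--544.

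\bibitem{LO06}
V. Lebedev and A. Olevski\u{\i}, \emph{$L^p$-Fourier multipliers with bounded powers}, Izv. Math. \textbf{70} (2006), 549--585.

\bibitem{Maz18}
V. Maz'ya, \emph{Seventy five (thousand) unsolved problems in analysis and partial differential equations}, Integral Equations Operator Theory \textbf{90} (2018), Paper No. 25.

\bibitem{San07}
T. Sanders, \emph{The Littlewood--Gowers problem}, J. Anal. Math. \textbf{101} (2007), 123--162.

\bibitem{Sto22}
D. Stolyarov, \emph{On Fourier multipliers with rapidly oscillating symbols}, arXiv:2203.04881.

\end{thebibliography}

\end{document}
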